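# Constant-Time Minimal Perfect Hashing with $n^\varepsilon$ Redundant Bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimal perfect hash function on $n$ keys needs about $n\log_2 e$ bits. Since 2001, the best space bound with constant query time has exceeded this by $O(n(\log\log n)^2/\log n)$ bits. We reduce the excess to $O(\log n)$ in the cell-probe model, and to $O(n^\varepsilon)$ on the word RAM for every $\varepsilon>0$. We also give a constant-time word-RAM structure with excess $n^{1-\Omega(\varepsilon)}$ that can be built in time $O(n^{1+\varepsilon})$. None of these results assumes free random hash functions.

## 1. Introduction

A minimal perfect hash function (MPHF) for a set $S\subseteq[u]$ of $n$ keys is a data structure that evaluates a function mapping $S$ bijectively onto $[n]=\{0,\dots,n-1\}$. Logarithms are binary. If time is ignored, the optimal size for $u\ge n^3$ is $n\log e+\log\log u\pm O(\log n)$ bits [Meh82, FK84]. Space beyond $n\log e+\log\log u$ is called *redundancy*. The central question is how small the redundancy can be when queries must be fast.

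### Previous results

Take $u=n^{O(1)}$.

- Schmidt and Siegel [SS90] obtained constant query time with $O(n)$ bits.
- Hagerup and Tholey [HT01] obtained constant query time, linear expected construction time and redundancy $O(n(\log\log n)^2/\log n)$. To our knowledge this is still the best redundancy with constant query time. See [L+25, HKLZ26] for recent accounts.
- RecSplit [EMV20] and ShockHash [LSW23] approach the optimum by searching for seeds of ideal hash functions. ShockHash has redundancy $O(\log n)$ and construction time $O(1.166^n)$, but a query reads a seed of $\Theta(n)$ bits.
- CONSENSUS [LSWZ25] also assumes ideal hash functions. For $\eta\in[n^{-3/7},1]$ it has redundancy $O(\eta n)$, expected construction time $O(n/\eta)$ and expected query time $O(\log(1/\eta))$.

For static dictionaries, constant query time with redundancy $n^\varepsilon$ is known [Yu20, HLYZZ24]. Those structures encode $S$ itself, which an MPHF cannot afford.

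### New results

**Theorem 1.** In the cell-probe model with cells of $\Omega(\log u)$ bits, every set of $n$ keys has an MPHF of $n\log e+\log\log u+O(\log n)$ bits that is evaluated with $O(1)$ probes.

This matches the optimal space for unbounded query time up to $O(\log n)$ bits.

The next two theorems concern the word RAM with $\Theta(\log n)$-bit words and $u=n^{O(1)}$. The space includes all hash functions and lookup tables. Query times are worst case, and constructions are Las Vegas.

**Theorem 2.** For every constant $\varepsilon>0$ there is an MPHF with $n\log e+O(n^\varepsilon)$ bits and $O(1)$ query time. It can be built in expected time $2^{O(n^\varepsilon)}$. The same space with $O(\log n)$ query time is achievable in expected polynomial time.

**Theorem 3.** There are constants $C,\delta>0$ such that, for every $\eta\in[n^{-\delta},1/\log n]$, an MPHF with $n\log e+O(\eta n)$ bits and $O(1)$ query time can be built in expected time $O(n/\eta^C)$. The query time does not depend on $\eta$.

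In particular, for small $\varepsilon>0$, construction time $O(n^{1+\varepsilon})$ gives redundancy $n^{1-\Omega(\varepsilon)}$.

We do not obtain redundancy $n^\varepsilon$, constant query time and polynomial construction time all at once. The construction in Theorem 3 is slower than those of [HT01] and [LSWZ25], and our constants are far from practical.

### Ideas and their sources

Theorem 1 hashes each key together with eight random fields of the data structure. We show that valid data structures are isolated from one another, so almost no bits are wasted. Weaver and Heule [WH20] experimented with a related scheme in which each key reads a few random bits.

Theorem 2 uses this idea in a splitting tree, as in RecSplit, but of constant depth. Seeds are stored in overlapping windows, as in CONSENSUS, with a recursion that needs only pairwise independence. To remove the ideal hash functions we adapt the variance-subsampling method of Gopalan, Kane and Meka [GKM15].

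Theorem 3 replaces exhaustive search by polar coding [Ari09, KU10]. Polar codes do not offer constant-time access to a symbol. We therefore store every wire of the encoding circuit, and recover the extra space by hiding another part of the MPHF in those wires. This combines bits-back coding [HvC93] with the sparsification idea behind augmented retrieval [HLYZZ24, HKLYZZ25].

## 2. Preliminaries

Throughout, $n$ is large and $\lambda=\lceil\log n\rceil$. Every construction checks its result and restarts on failure. We use two standard facts.

**Fact A** [Sie04, Tho13]. For every constant $\varepsilon>0$ and every domain of size $n^{O(1)}$, there are $n^{\Omega(1)}$-wise independent hash functions with uniform $O(\lambda)$-bit values, $O(n^\varepsilon)$-bit descriptions and $O(1)$ evaluation time. They rely on a random auxiliary table that is good with probability $1-o(1)$. One good table serves any number of independently drawn functions.

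We condition on this table being good.

**Fact B** [SSS95]. A sum of $K$-wise independent $[0,1]$-valued variables with mean $\mu\le K$ deviates from $\mu$ by $\mu/2$ or more with probability at most $e^{-\lfloor\mu/12\rfloor}$.

### Splits

A map from $N=fk$ keys to $[f]$ is *balanced* if it takes each value $k$ times. A uniformly random map is balanced with probability $2^{-I(N,f)}$, where
$$I(N,f)=\log\frac{f^N\,k!^f}{N!}.$$
We have
$$I(N,f)+f\,I(k,k)=I(N,N)\le N\log e,\qquad I(N,f)\le f\log(N+1).\tag{1}$$
The last bound holds because the balanced count vector is the most likely of at most $(N+1)^f$ count vectors.

### Isolation

Consider *candidates* $(\sigma,D)$ consisting of a *seed* $\sigma\in\{0,1\}^W$ and a *table* $D\in\{0,1\}^M$. A random experiment declares some candidates valid. A seed is *usable* if it occurs in a valid candidate.

Call the experiment *$p$-isolating* if each candidate is valid with probability $p$, any two candidates with different seeds are valid independently, and every candidate satisfies
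$$\sum_{D'\ne D}\Pr[(\sigma,D')\text{ valid}\mid(\sigma,D)\text{ valid}]\le n^{-4}.\tag{2}$$

Let $Z$ count the valid candidates. Let $Z'$ count the ordered pairs of distinct valid candidates with the same seed. With $\mu=2^{W+M}p$, a $p$-isolating experiment satisfies
$$\mathbb E(Z-\mu)^2\le2\mu,\qquad \mathbb EZ'\le n^{-4}\mu.\tag{3}$$

**Lemma 4.** Suppose $\mu\ge n^6$ and both bounds in (3) hold up to an additive 1. With probability $1-O(n^{-3})$, at least a $(1-2/n)2^Mp$ fraction of the seeds are usable.

*Proof.* At least $Z-Z'$ seeds are usable. Markov's inequality gives $\Pr[Z<\mu-\mu/n]\le3n^2/\mu$ and $\Pr[Z'>\mu/n]\le2n^{-3}$. ∎

## 3. Splitting by reading eight fields

Fix a set of $N=fk\le n$ keys. Put
$$I=I(N,f),\quad p=2^{-I},\quad b=10\lambda,\quad L=\max(0,\lfloor I/b\rfloor-1),\quad M=Lb.$$
Then $L\le n$ and $0\le I-M\le2b$. View a table $D$ as $L$ fields of $b$ bits.

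We use two hash functions $H_1$ and $H_2$. The value $H_1(\sigma,x)$ consists of eight $2\lambda$-bit numbers. Reducing them modulo $L$ gives addresses $a_1,\dots,a_8$. Define
$$h_{\sigma,D}(x)=H_2(\sigma,x,D[a_1],\dots,D[a_8])\in[f].$$
If $L=0$, no fields are read. A candidate is valid if $h_{\sigma,D}$ is balanced on the keys.

**Lemma 5.** If $H_1,H_2$ are fully random, this experiment is $p$-isolating.

*Proof.* Only (2) needs proof. We may assume $L\ge1$, so that $I\ge(L+1)b$.

*Step 1: $R\le N$ independent uniform values in $[f]$ have any prescribed count vector with probability at most $p^{R/N}$.*

The most even count vector is the most likely one. Its probability is $2^{-(t_1+\dots+t_R)}$, where $t_i=\log(f\lceil i/f\rceil/i)$. Write $t_1,\dots,t_N$ in $k$ consecutive rows of length $f$. Each row is decreasing, and each column is nonincreasing. So a prefix of a row has at least its proportional share of the row sum, and the row sums are nonincreasing. Hence
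$$t_1+\dots+t_R\ge\frac RN(t_1+\dots+t_N)=\frac RN\,I.$$

*Step 2: one competing table.*

Let $D'$ differ from $D$ in $j=\rho L$ fields. Let $\theta$ be the probability that a random address is one of these fields. Every address has probability between $0.95/L$ and $1.05/L$, so
$$\theta\ge0.95\rho,\qquad 1-\theta\le1.05(1-\rho).$$

Condition on the values of $h_{\sigma,D}$ on the keys. These values are independent of the addresses. So each key still reads a changed field independently, with probability $q=1-(1-\theta)^8$. Under $D'$, those keys get fresh uniform values and the others keep their values.

Put $\alpha=\ln(1/p)/N$, which lies in $[0,1]$ by (1). By Step 1, $D'$ is valid with conditional probability at most
$$P=(1-q+qe^{-\alpha})^N.$$
The inequalities $1-e^{-\alpha}\ge0.63\alpha$ and $e^\alpha-1\le2\alpha$ give, respectively,
$$P\le p^{0.63q},\qquad P\le p^{1-2(1-q)}.$$

If $\theta\le1/4$, concavity gives $q\ge3.5\theta$. Then $P\le p^{2\rho}\le2^{-2bj}$.

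If $\theta>1/4$, then $1-q\le(3/4)^7(1-\theta)\le(1-\rho)/4$. Then $P\le p^{(1+\rho)/2}\le2^{-b(L+j+1)/2}$.

*Step 3: summation.*

At most $\binom Lj2^{bj}$ tables differ from $D$ in $j$ fields. Use $\binom Lj\le L^j$ in the first case and $\binom Lj\le L^{L-j}$ in the second. The sum in (2) is at most
$$\sum_{j\ge1}(L2^{-b})^j+2^{-b/2}\sum_{i\ge0}(L2^{-b/2})^i\le2n^{-9}+2n^{-5}\le n^{-4}.\qquad∎$$

**Proof of Theorem 1.** Take $N=f=n$, so that balanced means bijective. By Lemma 5 and the Bonferroni inequality, each seed is usable with probability at least $2^Mp(1-n^{-4})\ge2^{-2b-1}$. These events are mutually independent, because different seeds use disjoint arguments of $H_1$ and $H_2$.

Take $W=\lceil\log\log u\rceil+\lambda+2b+1$. A fixed key set has no usable seed with probability at most $e^{-n\log u}<u^{-n}$. Hence one pair $H_1,H_2$ works for every key set. Make this pair part of the query algorithm.

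The data structure is a valid candidate. It has $W+M\le n\log e+\log\log u+O(\log n)$ bits. A query reads the seed and eight fields. ∎

## 4. Storing one element from each of many lists

To perform many splits, we must store their seeds with far less than one bit of waste per seed.

**Lemma 6.** Fix $\gamma\in(0,1/2]$. Let $V_1,\dots,V_m\subseteq\{0,1\}^w$ be lists of density at least $2^{-c}$, where $m\le n$ and $0<c\le w=O(\lambda)$. In expected time $n^{O(1)}$ one can build a structure of $mc+O(n^\gamma\lambda)$ bits that, given $i$, returns a fixed element of $V_i$ in $O(1)$ time.

*Proof.* Round $c$ up to a multiple of $2^{-\lambda}$. This adds at most 1 to $mc$. Append $3\lambda$ unconstrained bits to the strings and then discard elements, so that all lists have a common density $p$ with
$$(1-n^{-2})2^{-c}\le p\le2^{-c}.$$

Group the lists into *chains* of $B=\lceil n^\gamma\rceil$ lists. For each of the fewer than $B$ remaining lists, store an element explicitly.

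Put $r=7\lambda$, $W=14\lambda$ and $M=\max(0,\lfloor Bc\rfloor-r)$. Each chain will be represented by a candidate $(\sigma,D)$. For $1\le i\le B$, the *window* $D_i$ consists of the bits at those positions $y\in\{1,\dots,M\}$ for which the interval $(y-1,y+r]$ meets $((i-1)c,ic]$. It is a run of $O(\lambda)$ consecutive bits whose location is computable in $O(1)$ time.

Draw functions $g_1,\dots,g_B$ independently from pairwise independent families with $O(\lambda)$-bit descriptions and constant evaluation time. All chains share these functions. A candidate is valid for a chain if, for every $i$, the value $g_i(\sigma,D_i)$ lies in the chain's $i$-th list.

We claim that this experiment is $p^B$-isolating. Again only (2) needs proof. For $D'\neq D$, let $J\subseteq(0,Bc]$ be the union of the intervals $(y-1,y+r]$ over the positions $y$ where the tables differ. At least $|J|/c$ windows differ, so the term of $D'$ in (2) is at most $2^{-|J|}$.

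Each component of $J$ has the form $(y-1,y'+r]$ with $y\le y'$. Its length is $y'-y+1+r$, and it arises from at most $2^{y'-y+1}$ patterns of differences. Summing over the number $t$ of components bounds the sum in (2) by
$$\sum_{t\ge1}(M^22^{-r})^t\le n^{-4},$$
since $M\le n$. This proves the claim.

Since $Bc-M\le r+1$, we have $2^{W+M}p^B\ge n^6$. By Lemma 4, with probability $1-O(n^{-2})$ the usable seeds of every chain have density at least $2^{-c'}$, where
$$c'=Bc-M+O(1/n).$$
For each seed, dynamic programming along the chain decides usability and finds a table if one exists. Its state is the current window, so it takes polynomial time.

Apply the construction recursively to the $\lfloor m/B\rfloor$ lists of usable seeds, with fresh functions $g_i$. Then store, for each chain, a table that goes with its selected seed.

The recursion has depth $O(1/\gamma)$. Since $\lfloor m/B\rfloor(M+c')\le mc+O(1)$, each level wastes $O(B\lambda)$ bits. A query obtains its chain's seed recursively, reads one window and evaluates one function $g_i$. ∎

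## 5. Explicit hash functions and Theorem 2

The events in Lemma 5 involve many more keys than the independence supplied by Fact A. The following function nevertheless preserves their probabilities.

**Lemma 7.** Fix $\varepsilon>0$, a domain $\Omega$ of size $n^{O(1)}$ and $w=O(\lambda)$. There is a random function $H:\Omega\to\{0,1\}^w$, stored in $O(n^\varepsilon)$ bits and evaluated in $O(1)$ time, with the following property. For all functions $\psi_z$ ($z\in\Omega$) from $\{0,1\}^w$ to the complex unit circle,
$$\Big|\mathbb E\prod_{z}\psi_z(H(z))-\prod_z m_z\Big|\le2^{-n^{\gamma_0}}.$$
Here $m_z$ is the mean of $\psi_z$, and $\gamma_0>0$ is a constant independent of the $\psi_z$.

*Proof.* Let $\Delta=n^{\Theta(1)}$ be a power of two, small enough that Fact A supplies $K$-wise independence for $K=\Delta^3$. Choose a constant $d$ with $\Delta^d\ge|\Omega|$.

Hash each $z$, $K$-wise independently, to a $d$-digit number in base $\Delta$. Its *rank* is the number of leading zeros, so it has rank at least $j$ with probability $\Delta^{-j}$. Draw further independent $K$-wise independent functions $H^{(0)},\dots,H^{(d)}$, and set
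$$H(z)=H^{(\mathrm{rank}(z))}(z).$$

Multiplying each $\psi_z$ by a unit constant, assume $m_z\in[0,1]$. Write $\psi_z=e^{i\phi_z}$ with $|\phi_z|\le\pi$. Put $v_z=1-m_z$ and $v(A)=\sum_{z\in A}v_z$. Since $1-\cos t\ge t^2/5$ on $[-\pi,\pi]$, we have $\mathbb E\phi_z^2\le5v_z$.

*Claim. If $v(A)\le2\Delta^2$ and the hash values on $A$ are $K$-wise independent and uniform, then $\mathbb E\prod_A\psi_z$ is within $2^{-K/2}$ of $\prod_Am_z$.*

Let $X=\sum_A(\phi_z-\mathbb E\phi_z)$. Its first $K$ moments are the same as under full independence, and $K$ is even. By Taylor's theorem for $e^{iX}$, the error is at most $2\,\mathbb EX^K/K!$. Under full independence the summands are bounded and centered, so
$$\mathbb E(2X)^K/K!\le\mathbb E\cosh(2X)\le e^{O(v(A))}.$$
The error is therefore at most $2^{1-K}e^{O(\Delta^2)}\le2^{-K/2}$. This proves the claim.

If $v(\Omega)\le\Delta^2$, condition on the ranks and apply the claim to $\Omega$.

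Otherwise choose $j\le d$ with $\Delta<v(\Omega)\Delta^{-j}\le\Delta^2$. Let $A$ be the set of points of rank at least $j$. By Fact B, $v(A)\in[\Delta/2,2\Delta^2]$ except with probability $e^{-\lfloor\Delta/12\rfloor}$. Condition on such ranks. The hash values on $A$ are independent of those outside $A$. By the claim, the expectation of the whole product has modulus at most $e^{-\Delta/2}+2^{-K/2}$. Also $\prod_zm_z\le e^{-\Delta^2}$.

In both cases the error is at most $2^{-\sqrt\Delta}$. ∎

**Proposition 8.** For every constant $\varepsilon>0$ there is $\gamma>0$ such that the following holds. Suppose we are given $m$ sets of $N$ keys each, with $mN\le n$, and a power of two $f\le n^\gamma$ dividing $N$. Then balanced maps from all these sets to $[f]$ can be stored in
$$m\,I(N,f)+O(n^\varepsilon)$$
bits. Given a key and the index of its set, its value is found in $O(1)$ time. The expected construction time is $n^{O(1)}2^{I(N,f)}$.

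*Proof.* Use the construction of Section 3 with $W=2b+6\lambda$, so that $\mu\ge n^6$. Draw $H_1$ and $H_2$ independently from Lemma 7, and share them among all sets. Choose $\gamma$ so that their errors are at most $\xi=2^{-n^{2\gamma}}$.

Fix one set and two candidates, possibly equal. Their count vectors together form an element of $\mathbb Z_{N+1}^{2f}$. By Fourier inversion, the indicator that both are valid is an average of characters of this element, each multiplied by a unit constant.

For fixed $H_1$, such a character is a product of unit-modulus functions of the individual values of $H_2$. For fixed $H_2$, it is such a product over the individual values of $H_1$. Replace first $H_2$ and then $H_1$ by a fully random function. By Lemma 7, the probability that both candidates are valid changes by at most $2\xi$.

By (1), there are only $2^{W+M}=2^{O(n^\gamma\log n)}$ candidates. So both expectations in (3) differ by $o(1)$ from their values under full randomness. Lemmas 5 and 4 now show that, with probability $1-O(n^{-2})$, the usable seeds of every set have density at least $2^{-c}$, where $c=I-M+O(1/n)$.

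Find these lists by trying all candidates. Store one usable seed per set by Lemma 6, and store the corresponding tables in an array. The total size is $mc+mM+O(n^\varepsilon)=mI+O(n^\varepsilon)$. ∎

**Proof of Theorem 2.** Sort the keys and cut them into runs whose sizes are the powers of two in the binary expansion of $n$. Build a trie of degree about $n^{\varepsilon/2}$ and constant depth on the $O(\log n)$ boundary keys. It finds a key's run and that run's offset in $O(1)$ time, using $O(n^{\varepsilon/2}\log^2n)$ bits.

Take $\gamma\le\varepsilon/2$ from Proposition 8 applied with $\varepsilon/2$. Let $f$ be the largest power of two not exceeding $n^\gamma$. Split each run repeatedly into $f$ equal parts until only single keys remain, using a smaller fanout at the last level if necessary. Use Proposition 8 once for each level of each run. There are $O(1/\gamma)$ levels, and a key's sequence of parts gives its position within its run.

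By (1), the main terms for a run of size $N$ add up to $I(N,N)\le N\log e$. All other terms total $O(n^\varepsilon)$. The construction time is $n^{O(1)}(n+1)^f=2^{O(n^\varepsilon)}$.

Taking $f=2$ instead gives $O(\log n)$ levels, the same space bound and polynomial construction time. ∎

## 6. Fast construction: Theorem 3

We will cut the keys into *groups* of exactly $N$ keys, where $N$ is a large power of two. We can then afford time polynomial in $N$ per group, and shared tables of size polynomial in $N$.

Stage one splits each group into parts of polylogarithmic size $k$. Stage two finishes with Proposition 8, which is fast for such small parts.

The parameters of this section are as follows. Let $g$ be the power of two in $[\sqrt{\log N},2\sqrt{\log N})$, and put
$$k=g^{40},\quad f=N/k,\quad I=I(N,f),\quad a=N/k^{1/4},\quad T=a\log^2N.$$
Let $B=2^\beta=N^{c_1}$ and $Q=2^w=N^{c_2}$, for integer constants $c_1,c_2$ chosen below. Put $\ell=Tw$. Since $k^{1/4}\ge\log^5N$, for any such constants and large $N$ we have
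$$\beta\ell\le N.\tag{4}$$

### 6.1 Sampling a split

The keys of a group will have distinct names in $[N^3]$. A fully random table assigns to each name $x$:

- a *bucket* $j(x)$, geometrically distributed on $\{1,2,\dots\}$ with parameter $1/a$, where values above $T$ are recorded as $\infty$;
- a uniform value $y(x,s)\in[f]$ for every $s\in[Q]$.

Let $Y$ consist of the $N$ rows of this table that belong to the group's keys. Its distribution does not depend on the keys.

A *seed string* $X=(s_1,\dots,s_T)\in\{0,1\}^\ell$ sends $x$ to $y(x,s_{j(x)})$. It is *valid* if every key has a finite bucket and this map is balanced.

**Lemma 9.** There is a distribution of $X$ given $Y$ such that, for some $\zeta=O(TQ^{-1/8})$:

1. $X$ is valid with probability at least $1-\zeta$, over both $Y$ and $X$.
2. The conditional entropy satisfies $\mathrm{Ent}(X\mid Y)\ge\ell-I-O(\ell\zeta)$.
3. The probability of each bit of $X$, given $Y$ and the earlier bits, is a rational number computable in time $N^{O(1)}$.

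*Proof.* We use a sequential form of the likelihood encoder [SCP16]. Reveal the buckets of all keys. Let $\pi$ be an independent, uniformly random balanced map.

*The real process.* Process the buckets in order. For an assignment $y$ of values to the $K$ keys of bucket $i$, define its weight
$$\omega_i(y)=f^K\Pr[\pi\text{ agrees with }y\mid\pi\text{ agrees with the earlier assignments}].$$
A uniform $y$ has mean weight 1. Let $y_s$ be the assignment produced by seed $s$, and let $\Gamma_i=Q^{-1}\sum_s\omega_i(y_s)$. Choose $s_i=s$ with probability $\omega_i(y_s)/(Q\Gamma_i)$. If $\Gamma_i=0$, choose this seed and all later seeds uniformly.

The weight is a product over the keys of the bucket, taken one at a time. If $R$ keys are still unassigned and part $j$ has $r_j$ free places, assigning the next key to part $j$ contributes the factor $fr_j/R$. This proves statement 3.

*The planted process.* For comparison, in step $i$ choose $s_i$ uniformly, let $y_{s_i}$ agree with $\pi$, and choose all other $y_s$ uniformly. Given the same past, the law of a planted step is the law of a real step multiplied by $\Gamma_i$. The two steps therefore have total variation distance $\frac12\mathbb E|\Gamma_i-1|$, where the expectation is over independent uniform $y_s$.

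*Planted weights are small.* For a given $R$, the number $r_j$ in the planted process is hypergeometric with $k$ draws and mean $R/f$. By Hoeffding's inequality, $r_j\le R/f+k^{3/4}$ for all $R$ and $j$, except with probability $N^2e^{-2\sqrt k}$. This is smaller than any fixed power of $1/N$.

When these bounds hold, each factor is at most $(R+a)/R$. If $R$ keys remain before bucket $i$ and it contains $K$ of them, then
$$\omega_i(y_{s_i})\le\binom{R+a}K\Big/\binom RK.$$
Given $R$, the number $K$ is binomial with parameters $R$ and $1/a$. So the right side has expectation at most $(1-1/a)^{-a}\le4$. Hence the planted weight exceeds $\sqrt Q$ with probability at most $5/\sqrt Q$.

*The processes are close.* Let $e_i$ be the conditional probability of that last event, given the past. Equivalently, $e_i$ is the mean of $\omega_i\mathbf 1[\omega_i>\sqrt Q]$ on a uniform assignment. The remaining part of $\omega_i$ has variance at most $\sqrt Q$. Therefore
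$$\mathbb E|\Gamma_i-1|\le Q^{-1/4}+2e_i.$$
Averaged over planted pasts, this is $O(Q^{-1/4})$. So the two processes have total variation distance $O(TQ^{-1/4})$.

The same bound and Markov's inequality show that a planted step has $\Gamma_i<1-Q^{-1/8}$ with probability $O(Q^{-1/8})$. Here we use that multiplying the law by $\Gamma_i$ only makes this event less likely. Finally, some key has bucket $\infty$ with probability at most $Ne^{-\log^2N}$.

*Conclusion.* With probability at least $1-\zeta$, the real process has only finite buckets and $\Gamma_i\ge1-Q^{-1/8}$ for all $i$. Then every chosen weight is positive, so $X$ is valid. The weights multiply to $2^I$, and so
$$-\log\Pr[X\mid Y]=\ell-I+\sum_i\log\Gamma_i\ge\ell-I-O(\zeta).$$
The left side is always nonnegative. Taking expectations proves statement 2. ∎

### 6.2 Prescribing linear functions of the seeds

A *batch* consists of $B$ groups with independent tables. Write $\mathbf Y$ for their $B$ copies of $Y$. Write their seed strings as the rows of a $B\times\ell$ binary matrix $\mathbf X$.

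Let $G=G_\beta\cdots G_1$ be Arıkan's $B\times B$ polar transform [Ari09]. Up to a reordering of coordinates, each layer $G_t$ applies $(x,x')\mapsto(x\oplus x',x')$ to disjoint pairs.

The next lemma uses standard polar coding arguments [Ari09, KU10, GX13]. We include a proof because its constants must not depend on the distribution of $(X,Y)$.

**Lemma 10.** There is an absolute constant $c>0$ such that, in time $N^{O(1)}$ and with probability at least $0.9$, one can find a set $F$ of matrix positions with these properties.

1. $|F|\ge B\cdot\mathrm{Ent}(X\mid Y)-O(\ell B^{1-c})$.
2. Given $\mathbf Y$ and $v\in\{0,1\}^F$, an algorithm with expected time $N^{O(1)}$ either aborts or outputs $\mathbf X$ with $(G\mathbf X)_F=v$. If $v$ is uniform and independent of $\mathbf Y$, then $(\mathbf X,\mathbf Y)$ is within total variation distance $2\ell/B^2$ of $B$ independent copies of $(X,Y)$.

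*Proof.* Take $B$ independent copies of $(X,Y)$ and reveal $G\mathbf X$ entry by entry, one column after another. For an entry, let $P$ be its probability of being 1, given $\mathbf Y$ and the earlier entries. Arıkan's successive cancellation recursion computes $P$ exactly, in polynomial time, from the probabilities in Lemma 9(3). Call $\mathbb E|2P-1|$ the entry's *bias*.

For any bit with side information and conditional probability $P$, put $z=2\,\mathbb E\sqrt{P(1-P)}$. The bit's conditional entropy is at most $z$. By Jensen's inequality, its bias is at most $\sqrt{1-z^2}$.

Fix a column. Let $h$ be the entropy of the corresponding bit of $X$, given $Y$ and the earlier bits. By the recursive structure of $G$, a uniformly random entry of this column, with its side information, arises from that bit by $\beta$ independent random steps. Each step takes two independent copies of the current bit and its side information. With probability $1/2$ each, it passes to their XOR (*minus*) or to the second bit given their XOR (*plus*).

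The conditional entropy is a martingale under these steps, and
$$z^+=z^2,\qquad z\sqrt{2-z^2}\le z^-\le2z-z^2.$$
The identity is a direct calculation. For the inequalities, let $x,y$ be the values of $2\sqrt{P(1-P)}$ for the two copies. The value for the XOR is $\sqrt{x^2+y^2-x^2y^2}$, which is convex in each argument and at most $x+y-xy$.

*First half of the steps.* Let $\Phi=z(1-z^2)$. A plus step multiplies $\Phi$ by $z(1+z^2)$. A minus step multiplies it by at most $(2-z)(1-z^2)$. These two factors sum to $2-2z^2(1-z)$. So the mean of their square roots is below 1 on $(0,1)$, and it equals $1/\sqrt2$ at both endpoints. By compactness, it is at most an absolute constant $\Lambda<1$.

After $t=\lfloor\beta/2\rfloor$ steps, $\mathbb E\sqrt\Phi\le\Lambda^t$. Except with probability $\Lambda^{t/2}$, we then have $z\le2\Lambda^t$ or $1-z^2\le2\Lambda^t$. Since the mean entropy is still $h$, the second alternative has probability at least $h-3\Lambda^{t/2}$.

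*Second half.* Under that alternative, $E=-\log(1-z^2)$ is at least $\alpha\beta$ for an absolute constant $\alpha>0$. A minus step at least doubles $E$, and a plus step lowers it by at most 1.

Divide the remaining steps into $J$ nearly equal segments. Choose the constant $J$ so that each segment has at most $\alpha\beta/4$ steps and $1.5^J\alpha\ge6$. With probability $1-B^{-\Omega(1)}$, every segment contains a minus step. Each segment then multiplies $E$ by at least $1.5$, so finally $E\ge6\beta$.

Thus at least an $h-O(B^{-c})$ fraction of the column's entries have bias at most $B^{-3}$.

*The set and the algorithm.* Estimate every bias to within $B^{-3}$ by sampling. Let $F$ contain the entries whose estimate is at most $2B^{-3}$. Summing over the columns gives property 1.

The algorithm generates $G\mathbf X$ in order. It copies the entries in $F$ from $v$ and samples every other entry with its conditional probability $P$. It aborts if it reaches a prefix of probability zero. Finally it applies $G^{-1}$.

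Couple this with the true process. An entry in $F$ has bias at most $3B^{-3}$, so it causes the first disagreement with probability at most $1.5B^{-3}$. There are at most $\ell B$ such entries, which proves property 2. ∎

Choose $c_1\ge2$ so that $B^c\ge N$. Then choose $c_2$ so that $\zeta\le1/(N^2B)$. Lemmas 9 and 10, together with (4), give
$$\ell B-|F|\le B\,(I+O(1)).\tag{5}$$

### 6.3 Constant-time access

Storing only the entries of $G\mathbf X$ outside $F$ would meet our space goal, but recovering a seed would be slow. We store a longer string instead, and make it carry other useful data. Put
$$\kappa=(\beta-1)\ell B+|F|.$$
By (4), $\kappa\le BN$. Add to the random tables of each batch a uniform *mask* in $\{0,1\}^F$.

**Lemma 11.** Let a $\kappa$-bit message be independent of the batch's tables and mask. With probability $1-O(N^{-2})$, one can compute in expected time $N^{O(1)}$ a *carrier* of $\beta\ell B$ bits with two properties.

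1. It explicitly contains a valid seed string for every group of the batch.
2. Any $O(\log N)$ consecutive bits of the message can be recovered in $O(1)$ time, using the mask and a lookup table of size $N^{O(1)}$ that depends only on $F$.

*Proof.* Regard the message as $B\times\ell$ matrices $A_1,\dots,A_{\beta-1}$ together with a vector $A_\beta\in\{0,1\}^F$. The carrier consists of the matrices
$$P_0=\mathbf X,\qquad P_t=G_tP_{t-1}\oplus A_t\quad(1\le t<\beta).$$
We require
$$(G_\beta P_{\beta-1})_F\oplus\text{mask}=A_\beta.\tag{6}$$

By linearity, $G_\beta P_{\beta-1}$ is $G\mathbf X$ plus a matrix that depends only on the message. So (6) has the form $(G\mathbf X)_F=v$. The mask makes $v$ uniform and independent of $\mathbf Y$. Lemma 10 supplies such an $\mathbf X$ with all rows valid, except with probability $B\zeta+2\ell/B^2=O(N^{-2})$.

Cut all matrix rows into $w$-bit fields. For $t<\beta$, a field of $A_t=P_t\oplus G_tP_{t-1}$ is the XOR of at most three stored fields. By (6), the bits of $A_\beta$ within one field are determined by at most two stored fields and the mask. The lookup table extracts the positions that belong to $F$.

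A field may contain very few bits of $A_\beta$. We therefore lay out the message so that the fields of $A_\beta$ alternate with the full fields of $A_1$. Any $O(w)$ consecutive message bits then lie in $O(1)$ fields. The lookup table records the field and offset of every message position. ∎

### 6.4 Assembly

**Stage two.** After stage one, a batch consists of $Bf$ parts of size $k=g^{40}$. Name each key by its group within the batch and its name within the group. Apply Proposition 8 forty times with fanout $g$, with $BN$ in place of $n$ and with $\varepsilon=1/2$.

This takes expected time $N^{O(1)}$, since $g\log(k+1)=o(\log N)$. By (1), the result is a string of
$$Bf\,I(k,k)+O(B)\tag{7}$$
bits, including its own hash functions. A query reads $O(1)$ fields of $O(\log N)$ bits from it. Pad the string to a fixed length of the form (7). This length is at least $BN\ge\kappa$, because $I(k,k)\ge k$ for large $k$.

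**Blocks.** A *block* consists of $N$ batches with independent tables and masks. Process its batches in order. The first carrier holds the all-zero message. Each later carrier holds the first $\kappa$ bits of the previous batch's stage-two string, and those bits are not stored anywhere else.

Each message is independent of the tables and mask of the batch that carries it. So the block is built successfully with probability $1-O(1/N)\ge1/2$.

A carrier is longer than its message by $\ell B-|F|$ bits. By (5), (7) and (1), the block occupies at most
$$N\big(\ell B-|F|+Bf\,I(k,k)+O(B)\big)+\kappa\le NB\,\big(N\log e+O(1)\big)$$
bits. This is $N\log e+O(1)$ bits for each of its $NB$ groups.

A query looks up its key's bucket, reads one seed from its own batch's carrier, and looks up its part. It then runs the stage-two query. Each field it needs is either stored directly or recovered from the next carrier. Carriers themselves are always stored directly, so there is no further indirection. The query takes $O(1)$ time.

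**Proof of Theorem 3.** Let $N$ be the power of two in $[\eta^{-3},2\eta^{-3})$. Then $N\ge\log^3n$.

*Forming groups.* Hash the keys into between $4n/N$ and $8n/N$ bins, using a $2\lambda$-wise independent function from Fact A with an $O(\sqrt n)$-bit description. Apply Markov's inequality to the number of $2\lambda$-subsets of a bin. It shows that a given bin has more than $N$ keys with probability at most
$$\Big(\frac{N/4}{N-2\lambda}\Big)^{2\lambda}\le n^{-2}.$$
So with high probability no bin has more than $N$ keys.

Radix sort the keys by (bin, key) and cut the list into groups of exactly $N$ keys, plus a remainder. Each bin meets at most two of these pieces. For each bin, store the index of the first piece and the first key of the second, if there is one. This identifies a key's group in $O(1)$ time.

For each group, store a universal hash function that maps its keys injectively into $[N^3]$. The bins and these functions cost $O((n/N)\log n)$ bits in total.

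*Forming blocks.* Collect consecutive groups into blocks. Fewer than $N^2B$ keys are left over. Store them with explicit hash values in a constant-time dictionary [FKS84], using $N^{O(1)}$ bits.

*Sharing the random tables.* Compute $F$ once. Draw and store $2\lambda$ independent copies of the tables and masks that one block needs. Since $\lambda\le N$, these take $N^{O(1)}$ bits.

Each block tries the copies in turn and records the index of one that works. A given block fails on all copies with probability at most $n^{-2}$. So all blocks succeed with high probability. They have equal length and are stored in an array.

*Totals.* A key's hash value is $N$ times its group index plus its position within the group. The total space is
$$n\log e+O\big((n/N)\log n+N^{O(1)}+\sqrt n\big).$$
This is $n\log e+O(\eta n)$ when $\eta\ge n^{-\delta}$ and the constant $\delta$ is small enough. The expected construction time is $nN^{O(1)}=O(n/\eta^C)$. ∎
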